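# A sharp quantitative Hofer–Zehnder theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shelukhin proved that, on a closed monotone symplectic manifold with semisimple rational quantum homology, a Hamiltonian diffeomorphism with homologically more fixed points than the total Betti number has a simple periodic orbit of every large prime period $p$. We prove that it has at least $cp$ such orbits, counted homologically, and that this order of growth is optimal. We also weaken semisimplicity to generic semisimplicity, which covers all monotone del Pezzo surfaces. Under an open and dense condition on the fixed points, we obtain $cp$ geometrically distinct orbits, degenerate or not.

## 1. Introduction

Throughout, $(M^{2n},\omega)$ is closed, connected and monotone, normalized so that $[\omega]=2c_1\neq0$ on $\pi_2(M)$. We fix a one-periodic Hamiltonian $H$ with time-one map $\phi$, and put $H^{(k)}(t,x)=kH(kt,x)$.

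Let $\mathrm{Fix}(\phi^k)$ be the set of fixed points of $\phi^k$ whose trajectory is contractible. A *simple $k$-orbit* is a $\phi$-orbit of cardinality $k$ in $\mathrm{Fix}(\phi^k)$. Let $P(k)$ be the number of simple orbits of period at most $k$. For a field $K$, put
$$N_K=\sum_{x\in \mathrm{Fix}(\phi)}\dim_K HF^{\rm loc}(\phi,x;K),\qquad B_K=\dim_K H_*(M;K).$$
We write $N=N_{\mathbb Q}$ and $B=B_{\mathbb Q}$.

### Previous results

Franks [F] proved that a Hamiltonian diffeomorphism of $S^2$ has two or infinitely many periodic points. Strong growth estimates are known in dimension two; see [FH] and the survey [BH]. Hofer and Zehnder conjectured a higher-dimensional version, and the main result toward it is the following.

> **Theorem (Shelukhin [S]).** Suppose that the even quantum homology of $M$ over $K$ is semisimple, $\mathrm{Fix}(\phi)$ is finite, and $N_K>B_K$. Then $\phi$ has infinitely many periodic points. If $\operatorname{char}K=0$, it has a simple $p$-orbit for every sufficiently large prime $p$.

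Other proofs of special cases appear in [Al, CGG]. Atallah and Lou [AL] extended the theorem to semipositive manifolds with semisimple quantum homology, and Bai and Xu [BX] extended it to toric manifolds. Bai, Shelukhin, Wilkins and Xu [BSWX] recently gave complementary criteria on general manifolds.

To my knowledge, the best growth estimate in this setting for $n>1$ is still one orbit per large prime. It gives $P(k)\ge ck/\log k$, and $ck^2/\log k$ periodic points of period at most $k$.

### New results

Let $\Gamma$ be the image of $\pi_2(M)$ in $H_2(M;\mathbb Z)/\text{torsion}$. In a basis $\{e_i\}$ of $H_{\rm ev}(M;\mathbb Z)/\text{torsion}$, the small quantum product has structure constants in $\mathbb Z[\Gamma]$. Put
$$\mathfrak d=\det\big(\operatorname{tr}(e_i*e_j*\,\cdot\,)\big)\in\mathbb Z[\Gamma].$$
Following [OT, U], call $M$ *generically semisimple* if $\mathfrak d\ne0$. Shelukhin's hypothesis in characteristic zero is the stronger condition that $\mathfrak d$ does not vanish at the trivial character of $\Gamma$.

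For a prime $p$, set
$$w_p(\phi)=\sum_{O}\dim_{\mathbb F_p}HF^{\rm loc}(\phi^p,x_O;\mathbb F_p).$$
Here $O$ runs over the simple $p$-orbits and $x_O$ is **one** point of $O$. We set $w_p=\infty$ if there are infinitely many such orbits. If the simple $p$-orbits are nondegenerate, $w_p$ is their number.

**Theorem A.** *Suppose that $M$ is generically semisimple, $\mathrm{Fix}(\phi)$ is finite, and $N>B$. Let $\eta>0$ be the least distance between distinct points of the action spectrum of $H$. Then for all sufficiently large primes $p$,*
$$w_p(\phi)\ \ge\ (N-B)\Big(\frac{\eta\,p}{16n}-1\Big).$$
*In particular, if the simple orbits of prime period are nondegenerate, then for some $c>0$ and all large $k$ we have $P(k)\ge ck^2/\log k$, and there are at least $ck^3/\log k$ periodic points of period at most $k$.*

This improves the previous estimate by a factor of $p$, already on $\mathbb{CP}^n$. It also applies to more manifolds. By Bayer and Manin [BM, §3], every del Pezzo surface is generically semisimple, whereas the monotone blow-ups of $\mathbb{CP}^2$ at $5,6,7$ or $8$ points do not have semisimple quantum homology. These four surfaces are not toric either, so the theorems of [S, AL, BX] do not cover them.

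Theorem A follows from an inequality valid on every monotone manifold. Let $\beta$ and $\beta_{\rm tot}$ denote the maximum and the sum of the lengths of the finite Floer bars. We allow coefficients twisted by a character $\rho:\Gamma\to K^\times$, as in §3.

**Theorem B.** *Let $K$ have odd characteristic $p$, and let $\mathrm{Fix}(\phi^p)$ be finite. Put*
$$\Omega_p=\sum_{O}\dim_K HF^{\rm loc}(\phi^p,x_O;K),$$
*where $O$ runs over all $\phi$-orbits in $\mathrm{Fix}(\phi^p)$. Then, for every $\rho$,*
$$(\Omega_p-B_K)\,\beta(\phi^p)\ \ge\ p\,\beta_{\rm tot}(\phi).$$

The corresponding estimate in [S] counts points, so it counts each simple orbit $p$ times.

The next theorem removes the multiplicities, and in a limsup sense the logarithm, under a condition on the fixed points. For $x\in\mathrm{Fix}(\phi^k)$, the *normalized augmented action* of Ginzburg and Gürel [GG1] is
$$a(x)=\tfrac1k\big(\mathcal A_{H^{(k)}}(\bar x)-\Delta_{H^{(k)}}(\bar x)\big),$$
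where $\bar x$ is a capping and $\Delta$ is the mean index. It is independent of the capping and of $k$, and it is constant on $\phi$-orbits. It was used in [GG1, GG3] to detect infinitely many orbits.

**Theorem C.** *Let $M$ be generically semisimple. Let $\phi$ be nondegenerate with $N>B$, and suppose that the numbers $a(x)$, $x\in\mathrm{Fix}(\phi)$, are pairwise distinct.*

1. *For some $c>0$ and all large primes $p$, there are at least $cp$ distinct simple $p$-orbits.*
2. *If moreover $\pi_1(M)=0$ and all iterates of $\phi$ are nondegenerate, then $\limsup_{k\to\infty}P(k)/k^2>0$.*

Nondegeneracy of $\phi$ together with distinctness of the $a(x)$ is a $C^\infty$-open and dense condition on $H$. For density, add to $H$ small functions that are constant near each one-periodic trajectory.

**Theorem D.** *In every dimension there is an example satisfying the hypotheses of Theorem A with $w_p(\phi)=O(p)$.*

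We do not treat non-monotone manifolds. As in [S], fixed points with zero local Floer homology do not count toward $N$.

## 2. Filtered complexes

Let $\Lambda=\Lambda_K$ be the Novikov field of series $\sum a_iT^{\lambda_i}$ with $a_i\in K$ and $\lambda_i\to\infty$. Let $v$ be its valuation and $\Lambda_0=\{v\ge0\}$. The residue field of $\Lambda_0$ is $K$.

A *filtered complex* is a finite-dimensional $\Lambda$-space $C$ with a differential $d$, a basis $x_i$ and real *levels* $A_i$, such that
$$C^0=\bigoplus\nolimits_i\Lambda_0\,T^{A_i}x_i$$
is preserved by $d$. Matrices are written in the basis $T^{A_i}x_i$. The *reduction* of $C$ is $\bar C=C^0\otimes_{\Lambda_0}K$.

By [UZ] (see also [S, §3]), $C^0$ is a direct sum of copies of $\Lambda_0$ with zero differential and of complexes
$$\Lambda_0\xrightarrow{\,T^{b_j}\,}\Lambda_0,\qquad b_1\ge\dots\ge b_r\ge0,\quad r=\operatorname{rank}d.$$
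The *bar lengths* $b_j$ are the exponents in the Smith normal form of $d$. Put $b_j=0$ for $j>r$, and set $\beta=b_1$ and $\beta_{\rm tot}=\sum b_j$. Thus $\beta$ is the least $t\ge 0$ such that $T^t$ kills the torsion of $H(C^0)$.

**Lemma 1.**

1. *$\beta_{\rm tot}$ is the least valuation of an $r\times r$ minor of $d$.*
2. *$\dim_KH(\bar C)=\dim_\Lambda H(C)+2\,\#\{j:b_j>0\}$.*
3. *If all entries of $d$ lie in $K+T^\eta\Lambda_0$, then every positive $b_j$ is at least $\eta$.*
4. *If two filtrations of $(C,d)$ have the same basis and levels differing by at most $\delta$, then $|b_j-b_j'|\le2\delta$ for all $j$.*

*Proof.* Parts 1 and 2 are read off from the normal form. In part 3, $d$ is congruent modulo $T^\eta$ to a matrix over $K$, whose Smith form has only the entries $0$ and $1$.

For part 4, the Smith form shows that $\#\{j\le r:b_j<t\}$ is the least rank of a matrix $E$ over $\Lambda$ such that all entries of $d-E$ have valuation at least $t$. Changing the levels conjugates by a diagonal matrix and changes the valuation of each entry by at most $2\delta$. Hence
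$$\#\{j\le r:b_j'<t-2\delta\}\le\#\{j\le r:b_j<t\}$$
for all $t$. The same holds with the two filtrations exchanged. ∎

The next lemma is from [S, §5].

**Lemma 2.** *Let $(C,d)$ be a filtered complex. Let $d_u=d+\sum_{i\ge1}u^iD_i$ be a differential on $C\otimes\Lambda_{K((u))}$, where the sum is finite and the $D_i$ are matrices over $\Lambda_0\subset\Lambda_K$. Then $\operatorname{rank}d_u\ge\operatorname{rank}d$. If the ranks are equal, then $\beta_{\rm tot}(d_u)\le\beta_{\rm tot}(d)$.*

*Proof.* Each minor of $d_u$ is a polynomial in $u$ whose constant term is the corresponding minor of $d$. Its valuation is therefore no larger than that of this constant term. Apply Lemma 1(1). ∎

**Lemma 3.** *Let $S:C^0\to C^0$ be a chain map inducing zero on $H(C)$. Then $\beta(\operatorname{Cone}S)\le2\beta(C)$.*

*Proof.* Write $V=H(C^0)$ and $b=\beta(C)$. Consider the exact sequence
$$V\xrightarrow{S_*}V\xrightarrow{\ i\ }H\big((\operatorname{Cone}S)^0\big)\xrightarrow{\ \pi\ }V.$$
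By hypothesis, the image of $S_*$ is torsion.

Let $z$ be a class in the third module with $T^Lz=0$ for some $L$. Then $\pi z$ is torsion, so $\pi(T^bz)=0$, and $T^bz=i(y)$ for some $y\in V$. Now $T^Ly\in\ker i=\operatorname{im}S_*$, so $y$ is torsion. Hence $T^by=0$, and therefore $T^{2b}z=0$. ∎

## 3. Input from Floer theory

Fix a field $K$ and a homomorphism $\rho:\Gamma\to K^\times$. For a nondegenerate Hamiltonian $G$, let $CF(G)$ be the Floer complex generated over $\Lambda$ by capped contractible orbits, subject to
$$\bar x\#A=\rho(A)T^{\omega(A)}\bar x.$$
It is a filtered complex whose levels are the actions. The quantum product is twisted in the same way.

Recapping by $A$ lowers the action $\mathcal A$ and the Conley–Zehnder index $\mu$ by the same amount, $\omega(A)=2c_1(A)$. Thus $\sigma(x)=\mathcal A(\bar x)-\mu(\bar x)$ is independent of the capping.

We use the following five facts. The references are for $\rho=1$; general $\rho$ is treated afterwards.

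**(F1) Continuity** [UZ; S, §3]. We have $\dim_\Lambda H(CF(G))=B_K$. The bar lengths $b_j(G)$ are Lipschitz in the $C^0$-norm of $G$, so they extend to degenerate Hamiltonians. We write $b_j(\phi^k)=b_j(H^{(k)})$.

**(F2) Pairing** [UZ; S, §3]. The orbits of a nondegenerate $G$ can be partitioned into $B_K$ singletons and ordered pairs $(y,y')$. The indices within a pair have opposite parity, and the finite bar lengths are the numbers $\sigma(y)-\sigma(y')+1$. This is the graded normal form: a finite bar joins the actions of two capped orbits whose indices differ by one.

**(F3) Locality** [GG2; SZ; S, §§3, 6]. Suppose $\mathrm{Fix}(\phi^k)$ is finite. There is $\epsilon>0$ with the following property. If $G$ is sufficiently $C^2$-close to $H$, then Floer trajectories of $G^{(k)}$ of energy less than $\epsilon$ stay near a single trajectory of $H^{(k)}$. The same holds for continuation trajectories that change the almost complex structure. Here all almost complex structures are close to a fixed one, and all auxiliary perturbations are small. The Floer trajectories near $x$ compute $HF^{\rm loc}(\phi^k,x;K)$.

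**(F4) Boundary depth** [S, §§2, 4]. If the even quantum homology is semisimple, then $\beta(G)\le8n$ for all $G$.

**(F5) The Tate complex** [S, §6, building on Se, SZ]. Let $\operatorname{char}K=p$ be odd. Let $G$ and $G^{(p)}$ be nondegenerate, and put $C=CF(G^{(p)})$. On $(C\oplus C)\otimes\Lambda_{K((u))}$ there is a differential
$$d_{\rm Tate}=d_{\operatorname{Cone}S}+\sum_{i\ge1}u^iD_i,\qquad S=Q-R,$$
with the following properties.

* The sum is finite, and $S$ and the $D_i$ do not increase action.
* $Q$ is a continuation map for the fixed Hamiltonian $G^{(p)}$. The map $R$ is rotation of loops by $1/p$, composed with such a continuation map.
* The homology of $d_{\rm Tate}$ has dimension $2B_K$.
* The positive bar lengths of $d_{\rm Tate}$ are the positive numbers $p\,b_j(G)$, each repeated twice.

### Twisted coefficients

This subsection is needed only to weaken semisimplicity. Under Shelukhin's hypothesis in characteristic zero, one takes $\rho=1$ throughout. Deforming to a semisimple point is an idea used in [U, BX].

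Choose a capping for each orbit, giving iterated orbits the iterated cappings. The proofs of (F1)–(F5) use the Floer differential, continuation and PSS maps, the pair-of-pants product, the equivariant differential and product, and homotopies between their compositions. All of these count curves of genus zero. Together with the cappings, such a curve determines a class $A\in\Gamma$, and we multiply its contribution by $\rho(A)$.

The moduli spaces, signs, energies and degrees are unchanged. The class $A$ is locally constant on moduli spaces and additive under gluing. Hence the two ends of each compactified one-dimensional component receive the same weight, and all chain-level identities and action estimates persist.

Apart from these identities and estimates, and general algebra of filtered complexes, the proofs use three ingredients.

1. **Local computations.** These are the computation of local Floer homology and the invertibility of the local equivariant product, which is the leading term of the isomorphism behind (F5). The curves involved stay near one orbit and have $A=0$ with respect to the inherited cappings. Their weights are unchanged.
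2. **Poincaré duality for spectral invariants,** used in (F4). It comes from reversing Floer cylinders by $(s,t)\mapsto(-s,-t)$. This preserves orientation, and hence the class $A$. So the twisted complex of the reversed Hamiltonian is still dual to the twisted complex of $G$.
3. **The algebraic Tate homology of $CF(G)^{\otimes p}$,** used in (F5) and computed in [S] over $\mathbb F_p$. By the normal form in §2, every filtered complex over $K$ is isomorphic to a scalar extension of one over $\mathbb F_p$. So the computation applies.

Thus (F1)–(F5) hold for every $\rho$, with twisted quantum homology in (F4).

**Lemma 4.** *Let $M$ be generically semisimple. Let $K=\mathbb C$, or let $K=\overline{\mathbb F}_p$ with $p$ sufficiently large. Then $B_K=B$, and there is a $\rho$ for which $\beta(G)\le 8n$ for all $G$.*

*Proof.* Take $p$ so large that $H_*(M;\mathbb Z)$ has no $p$-torsion and $\mathfrak d\not\equiv0\pmod p$. A nonzero Laurent polynomial over an infinite field is nonzero at some point of the torus. So there is a $\rho$ with $\rho(\mathfrak d)\ne0$.

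Since the quantum product is graded, all classes occurring in $\mathfrak d$ have the same Chern number. The discriminant of the twisted even quantum homology is therefore $\rho(\mathfrak d)$ times a power of $T$. A finite-dimensional commutative algebra with nondegenerate trace form has no nonzero nilpotents, so it is semisimple. Now apply (F4). ∎

## 4. Proofs of Theorems A and B

### Rounding the action

Suppose that $\mathrm{Fix}(\phi^k)$ is finite. The action spectrum $\Sigma$ of $H^{(k)}$ is a finite union of cosets of the discrete group $\omega(\Gamma)$. Hence it has a least gap $\eta_k>0$.

Let $G$ be a one-periodic Hamiltonian that is $C^2$-close to $H$, with $G$ and $G^{(k)}$ nondegenerate. Each capped orbit of $G^{(k)}$ has action within $\delta$ of $\Sigma$, where $\delta\to0$ as $G\to H$. Assume $2\delta<\min(\eta_k,\epsilon)$, with $\epsilon$ as in (F3).

Define the *rounded action* of a capped orbit to be the point of $\Sigma$ nearest to its action. Rounding is nondecreasing and commutes with recapping. Hence the Floer differential, and for $k=p$ the operators $S$ and $D_i$, do not increase rounded action. Write $C'$ for $CF(G^{(k)})$ with the rounded levels.

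A trajectory contributes to the reduction $\bar C'$ exactly when its two ends have the same rounded action. Such a trajectory has energy at most $2\delta$, so it is local by (F3). Conversely, local trajectories preserve rounded action. Therefore
$$H(\bar C')=\bigoplus_{x\in\mathrm{Fix}(\phi^k)}HF^{\rm loc}(\phi^k,x;K).\tag{1}$$

Take $k=1$, so that $\eta_k=\eta$. Every exponent of $T$ in the differential of $C'$ is a nonnegative difference of two points of $\Sigma$. By (1) and Lemma 1(2),(3), the complex $C'$ has $(N_K-B_K)/2$ positive bars, each of length at least $\eta$. Applying Lemma 1(4) and letting $G\to H$ gives
$$\beta_{\rm tot}(\phi)\ge\tfrac12\,\eta\,(N_K-B_K).\tag{2}$$

### Proof of Theorem B

Take $k=p$. Let $Z$ be the cone of $S:C'\to C'$, and let $\widehat Z$ be the Tate complex. Both carry the rounded levels.

*Step 1: comparison with the Tate complex.* By Lemma 2 and (F5),
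$$\dim H(Z)\ge\dim H(\widehat Z)=2B_K.$$
On the other hand, $\dim H(Z)$ is twice the dimension of the kernel of $S_*$ on the $B_K$-dimensional space $H(C')$. Hence $S_*=0$, and the differentials of $Z$ and $\widehat Z$ have equal rank. By Lemma 2, (F5) and Lemma 1(4), for every integer $m\ge1$,
$$\beta_{\rm tot}(Z)\ \ge\ \beta_{\rm tot}(\widehat Z)\ \ge\ 2\sum_{j=1}^m\big(p\,b_j(G)-2\delta\big).\tag{3}$$

*Step 2: the length of the bars of $Z$.* Since $S_*=0$, Lemma 3 and Lemma 1(4) give
$$\beta(Z)\le2\beta(C')\le2\big(\beta(G^{(p)})+2\delta\big).\tag{4}$$

*Step 3: the number of positive bars of $Z$.* The reduction $\bar Z$ is the cone of $\bar Q-\bar R$ on $\bar C'$. Hence
$$\dim_KH(\bar Z)=2\dim_K\ker(\bar Q_*-\bar R_*).$$
By (F3), $\bar Q_*$ acts on each summand of (1) by a local continuation isomorphism. Rotation by $1/p$ takes the trajectory through $x$ to the trajectory through $\phi(x)$. So $\bar R_*$ takes the summand of $x$ to the summand of $\phi(x)$.

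An element $(\xi_x)$ of the kernel therefore satisfies
$$\xi_{\phi(x)}=\bar Q_*^{-1}\bar R_*\,\xi_x\qquad\text{for all }x.$$
It is determined by its components at one point of each $\phi$-orbit. Thus $\dim_KH(\bar Z)\le2\Omega_p$. Since $\dim H(Z)=2B_K$, Lemma 1(2) shows that $Z$ has at most $\Omega_p-B_K$ positive bars.

*Step 4.* Combining this count with (3) and (4), we get
$$\sum_{j=1}^m\big(p\,b_j(G)-2\delta\big)\le(\Omega_p-B_K)\big(\beta(G^{(p)})+2\delta\big).$$
Let $G\to H$ using (F1), and then let $m\to\infty$. ∎

### Proof of Theorem A

The one-periodic trajectories of $H$, contractible or not, lie in finitely many free homotopy classes. For large $p$, none of these classes has order $p$. Hence
$$\{x\in\mathrm{Fix}(\phi^p):\phi(x)=x\}=\mathrm{Fix}(\phi).\tag{5}$$
If $\mathrm{Fix}(\phi^p)$ is infinite, it follows that $w_p=\infty$. So assume it is finite.

Choose $K=\overline{\mathbb F}_p$ and $\rho$ as in Lemma 4. For large $p$, the universal coefficient theorem gives $N_K=N$. Also for large $p$, no $D\phi_x$ with $x\in\mathrm{Fix}(\phi)$ has a primitive $p$-th root of unity as an eigenvalue. Under this condition, [GG2, Theorem 1.1] gives an ungraded isomorphism
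$$HF^{\rm loc}(\phi^p,x;K)\cong HF^{\rm loc}(\phi,x;K).$$
Consequently $\Omega_p=N+w_p$. Theorem B, Lemma 4 and (2) now yield
$$8n\,(N+w_p-B)\ \ge\ \tfrac12\,p\,\eta\,(N-B),$$
which is the stated inequality. The growth estimates follow by summing over primes and applying the prime number theorem. ∎

## 5. Proof of Theorem C

This section uses no equivariant Floer theory. Take $K=\mathbb C$ and $\rho$ as in Lemma 4, and put $L=10n+2$. If $\mathrm{Fix}(\phi^k)$ is finite and $W\subset\mathbb R$, define
$$\chi_k(W)=\sum_{x\in\mathrm{Fix}(\phi^k),\ a(x)\in W}\operatorname{ind}(\phi^k,x),$$
where $\operatorname{ind}$ is the fixed point index.

**Lemma 5.** *Let $W_1,\dots,W_s$ be disjoint bounded intervals whose endpoints are at distance greater than $L/k$ from $a(\mathrm{Fix}(\phi^k))$. Then $\sum_i|\chi_k(W_i)|\le B$.*

*Proof.* Perturb $H^{(k)}$ slightly to a nondegenerate Hamiltonian. Each contractible fixed point $y$ of the perturbation is near a unique point $x(y)\in\mathrm{Fix}(\phi^k)$. The indices of the points near $x$ add up to $\operatorname{ind}(\phi^k,x)$.

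Action and mean index are continuous, and $|\mu-\Delta|\le n$. Hence
$$|\sigma(y)-k\,a(x(y))|\le n+1.$$
For a pair $(y,y')$ as in (F2), the bound $\beta\le8n$ gives $|\sigma(y)-\sigma(y')|\le8n$. Therefore
$$|a(x(y))-a(x(y'))|\le L/k.$$
So one of these two numbers lies in $W_i$ if and only if the other does. Paired points have opposite fixed point indices, and they cancel in $\chi_k(W_i)$. Only the $B$ singletons remain, and each contributes to at most one interval. ∎

Let $a_1,\dots,a_N$ be the values of $a$ on $\mathrm{Fix}(\phi)$. Choose $\tau>0$ smaller than half the least distance between them. For $0<t<\tau$, define the integer
$$E_k(t)=\prod_{i=1}^N\chi_k\big((a_i-t,a_i+t)\big).$$
Then $E_1(t)=\pm1$.

If $E_k(t)\ne0$, the absolute values of its factors add up to at least $N>B$. By Lemma 5, some $a_i\pm t$ is then within $L/k$ of $a(\mathrm{Fix}(\phi^k))$. A single $\phi$-orbit accounts in this way for a set of $t$ of measure at most $4NL/k$. Writing $o_k$ for the number of $\phi$-orbits in $\mathrm{Fix}(\phi^k)$, we obtain
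$$o_k\ \ge\ \frac{k}{4NL}\,\operatorname{meas}\{t\in(0,\tau):E_k(t)\ne0\}.\tag{6}$$

We also need a congruence of Dold type [D]. Let $p$ be an odd prime and let $\mathrm{Fix}(\phi^{pm})$ be finite. Suppose that its points fixed by $\phi^m$ are exactly those of $\mathrm{Fix}(\phi^m)$, and that they are nondegenerate for $\phi^{pm}$. Then
$$E_{pm}(t)\equiv E_m(t)\pmod p.\tag{7}$$
Indeed, the index of a nondegenerate fixed point is $(-1)^e$, where $e$ is the number of real eigenvalues greater than $1$. The parity of $e$ is unchanged by an odd power. The remaining points form free orbits of the $\mathbb Z/p$-action generated by $\phi^m$, and both $a$ and the index are constant on these orbits. So (7) holds factor by factor.

*Proof of part 1.* Let $p$ be a large prime. By (5), we may assume that $\mathrm{Fix}(\phi^p)$ is finite. Then (7) applies with $m=1$, so $E_p(t)\equiv\pm1\pmod p$ for all $t$. By (6), there are at least $\tau p/(4NL)-N$ simple $p$-orbits. ∎

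For part 2 we use an elementary sieve.

**Lemma 6.** *For every $A\ge1$ there are $c,X_0>0$ with the following property. Suppose that integers $E_m$, $m\ge1$, satisfy*
$$E_1\ne0,\qquad |E_m|\le(2m)^A,\qquad E_{pm}\equiv E_m\pmod p\ \text{ for all odd primes }p.$$
*Then $\#\{k\le X:E_k\ne0\}\ge cX$ for all $X\ge X_0$.*

*Proof.* Fix $z\ge3$, and call $k$ *rough* if all its prime factors exceed $z$. By Mertens' theorem, the rough numbers have density at least $c_0/\log z$, where $c_0>0$ is absolute. Let $P^+(m)$ be the largest prime factor of $m$, with $P^+(1)=1$. Put $y(m)=\max(z,P^+(m))$.

Suppose $k$ is rough and $E_k=0$. Multiply the prime factors of $k$ in nondecreasing order until $E$ first vanishes. This produces $m$ and a prime $p\ge y(m)$ with $mp\mid k$, $E_m\ne0$ and $E_{pm}=0$. By the congruence, $p\mid E_m$.

A nonzero $E_m$ has at most $2A\log(2m)$ prime divisors. Therefore the number of such $k\le X$ is at most
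$$2AX\sum_{m\ge1}\frac{\log(2m)}{m\,y(m)}.\tag{8}$$
By Mertens' estimates,
$$\sum_{P^+(m)\le y}\frac{\log(2m)}m=\prod_{p\le y}\Big(1-\frac1p\Big)^{-1}\Big(\log2+\sum_{p\le y}\frac{\log p}{p-1}\Big)=O(\log^2y).$$
Split the sum in (8) into the ranges $2^jz\le y(m)<2^{j+1}z$ for $j\ge0$. This bounds (8) by $O(AX\log^2z/z)$. For $z$ large in terms of $A$, this is less than $c_0X/(2\log z)$, and the lemma follows. ∎

*Proof of part 2.* Suppose that $P(X)=o(X^2)$. Then $P(X)\le C_1X^2$ for some $C_1$ and all $X>0$. Hence $\#\mathrm{Fix}(\phi^m)\le C_1m^3$, and $|E_m(t)|\le(2m)^A$ for some $A$ independent of $t$.

The hypotheses of part 2 make (7) valid for all $m$ and all odd primes. By Lemma 6, for large $X$ and uniformly in $t$,
$$\sum_{k\le X,\ E_k(t)\ne0}k\ \ge\ \tfrac12(cX)^2.$$
Integrating over $t$ and using (6) gives
$$\sum_{k\le X}o_k\ \ge\ \frac{\tau c^2}{8NL}\,X^2.$$

On the other hand, an orbit of minimal period $d$ lies in $\mathrm{Fix}(\phi^k)$ exactly when $d\mid k$. So
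$$\sum_{k\le X}o_k=\sum_{j\ge1}P(X/j).$$
This is $o(X^2)$ by dominated convergence, because $P(X/j)/X^2\le C_1/j^2$. We have reached a contradiction. ∎

## 6. Proof of Theorem D

We construct $\phi\in\mathrm{Ham}(S^2)$ with six fixed points such that, for every prime $p$, the map $\phi^p$ is nondegenerate and $\phi$ has at most $4p$ simple $p$-orbits. The product of $\phi$ with $n-1$ irrational rotations then proves the theorem on the monotone manifold $(S^2)^n$, whose quantum homology is semisimple.

Call an invariant circle *twisted* if it is $\{I=0\}$ in area-preserving coordinates $(\theta,I)\in\mathbb R/\mathbb Z\times(-\delta,\delta)$ in which the map is
$$(\theta,I)\mapsto(\theta+f(I),I),\qquad f'>0.$$
The coordinates may reverse orientation.

**The initial map.** The function $x^2-z^2$ on the unit sphere has four extrema and two saddles. Its nonconstant closed Hamiltonian trajectories fill four annuli. The period at level $h$, for $0<|h|<1$, is a constant multiple of
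$$\int_0^{2\pi}\big(\cos^2s+|h|(1+\sin^2s)\big)^{-1/2}ds,$$
as one sees by substituting $y=\sqrt{1-|h|}\sin s$. This has nonzero derivative in $h$.

Let $\phi_0$ be a short-time map of this flow, chosen so that the rotation numbers on each annulus fill $(0,\alpha)$ with $\alpha<1/2$ irrational. Then $\phi_0$ has six fixed points, and they are nondegenerate for all iterates. For each prime $p$, its points of minimal period $p$ form at most $2p$ twisted circles.

**Breaking one circle.** Consider a twisted circle with $f(0)=r/p$, where $p\nmid r$. Shrink $\delta$ so that $|f-r/p|<1/(2p)$. Let $\kappa$ be a cutoff function with compact support in $(-\delta,\delta)$ that equals $1$ near $0$. Put
$$F(\theta,I)=\int_0^I\big(f(s)-r/p\big)\,ds+\varepsilon\,\kappa(I)\cos(2\pi p\theta).$$
On the annulus, replace the map by the time-one map of $F$ composed with rotation by $r/p$. These two maps commute, so the $p$-th iterate is the time-$p$ map of $F$.

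For small $\varepsilon>0$, the new map $g$ is $C^\infty$-close to the old one and agrees with it near the boundary. It satisfies the twist condition $\partial_I(\theta\circ g)>0$. Moreover, $\partial_IF$ has the sign of $I$, and $|\partial_IF|<1/p$.

The region $\{F\le\varepsilon\}$ lies in a strip $|I|=O(\sqrt\varepsilon)$. In the coordinates $(\theta,I/\sqrt\varepsilon)$, the Hamiltonian vector field of $F$ has Lipschitz constant $O(\sqrt\varepsilon)$ on this strip. Trajectories in the region have bounded $\theta$-displacement in the universal cover. This has two consequences.

* All points of the region have $g$-rotation number $r/p$, so any period is divisible by $p$.
* Nonconstant closed trajectories in the region have period greater than $p$, by Yorke's bound $\text{period}\ge2\pi/\mathrm{Lip}$ [Y].

Thus the only fixed points of $g^p$ in this region are the $2p$ critical points of $F$. They form two $g$-orbits. They are nondegenerate for $g^p$, since the linearized vector field has small nonzero eigenvalues.

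The region $\{F>\varepsilon\}$ has two components, each foliated by invariant graphs over the $\theta$-circle. It contains no fixed points of $g^p$, because $0<|\partial_IF|<1/p$ there.

Each of these graphs is twisted. To see this, use action-angle coordinates $(\vartheta,J)$ for $F$, with $\vartheta$ increasing in $\theta$ along the graphs and $J$ increasing in $I$. Then $g(\vartheta,J)=(\vartheta+\tilde f(J),J)$. Write $\partial_I$ as a positive multiple of $s\,\partial_\vartheta+\partial_J$. The twist condition becomes
$$s+\tilde f'-s\circ g>0.$$
Averaging over $\vartheta$ gives $\tilde f'>0$.

On each component, the rotation number is therefore strictly monotone. It tends to $r/p$ at the separatrix and agrees with $f$ near the boundary. Hence, for every prime $\ell\ne p$, the points of minimal period $\ell$ form the same number of twisted circles as before. No fixed points of $g$ are created.

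**Conclusion.** Treat the primes in increasing order. For each $p$, break all circles of period $p$ inside disjoint annuli. This leaves at most $4p$ simple $p$-orbits, all nondegenerate.

Having a given finite number of fixed points, all nondegenerate, is a $C^1$-open condition. So we can choose the successive perturbations small enough that the maps converge in $C^\infty$ to a diffeomorphism $\phi$ which retains the conclusions of every stage. The limit preserves the area form of $S^2$, so it is Hamiltonian. ∎
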